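# Chow motives for modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every relation among Hecke correspondences that holds on cusp forms also holds, modulo rational equivalence, on Scholl's motive. Consequently every newform of weight at least 2, of any level and character, has a Chow motive on which the Hecke operators act by its eigenvalues. The rational equivalences come from torus localization on Quot schemes of abelian surfaces isogenous to a product of elliptic curves.

## 1. Introduction

Fix $k\ge1$ and a compact open subgroup $K\subset \mathrm{GL}_2(\mathbb A_f)$. Scholl [Sch] constructed a Chow motive $M_K$ over $\mathbb Q$ whose realization is the parabolic cohomology attached to the cusp forms $S_{k+2}(K)$. It is a direct factor of the motive of a Kuga–Sato variety, and the rational Hecke algebra $\mathcal H_K$ of all double cosets acts on it.

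To split off one newform, one needs an idempotent. The classical Hecke projectors were known to be idempotent only in cohomology. Scholl's motive of a newform is therefore only a motive modulo homological equivalence.

Wildeshaus's intermediate extension [W2] generalizes $M_K$ and its Hecke operators to Shimura varieties; see also [W1, Ca]. The passage to a single automorphic form meets the same obstacle there. Idempotents would lift under the Kimura–O'Sullivan conjecture, or under Wildeshaus's conjecture that Chow motives form a semi-primary category [W2, Conj. 3.4]. Both are open. We remove the obstacle for $\mathrm{GL}_2/\mathbb Q$ unconditionally.

**Theorem A.** *An element of $\mathcal H_K$ that acts as zero on $S_{k+2}(K)$ is zero as an endomorphism of the Chow motive $M_K$.*

**Corollary B.**

1. *Let $f=\sum a_mq^m$ be a newform of weight $k+2$, of any level and character. There is a Chow motive $M(f)$ over $\mathbb Q$, with coefficients in $\mathbb Q(f)$, lifting Scholl's homological motive of $f$. It is cut out by a Hecke correspondence, and $T_m=a_m$ in $\operatorname{End}M(f)$ for all $m$.*
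2. *There are Chow motives $M(\pi)$ with coefficients in $\overline{\mathbb Q}$, independent of $K$ and with realizations of rank two, and Hecke-equivariant isomorphisms*
$$M_K\otimes\overline{\mathbb Q}\cong\bigoplus_\pi \pi^K\otimes M(\pi).$$
*Here $\pi$ runs over the irreducible representations of $\mathrm{GL}_2(\mathbb A_f)$ in the cusp forms of weight $k+2$.*

In particular, all Chow groups and motivic cohomology groups of $M_K$, over any extension of $\mathbb Q$, decompose according to newforms. No other systems of Hecke eigenvalues occur in them.

**Earlier results.** In weight 2 these statements are classical, because the motive is that of a Jacobian. In higher weight the closest result I know is due to Du [Du], who proves that generating series of Heegner cycles are modular in the Chow group. On the way he uses Kummer surfaces to obtain Hecke relations among isogeny graphs, modulo classes supported over finitely many pairs of base points. Theorem A has no error term, as is needed to produce idempotents. It also covers all levels and all double cosets, including those at bad primes. We do not prove that $M(f)$ is finite-dimensional in Kimura's sense.

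**Method.** Localization on relative Quot schemes was used by Marian–Oprea–Pandharipande [MOP] to relate Noether–Lefschetz classes. The version with fixed determinant, combined with the recursion of [EGL] in Chow groups, is used in the proof of Bloch's conjecture in [OA]. In §3 we apply this technique to families of abelian surfaces. We compute only the leading terms of the resulting relations. In §4 we identify them completely with Jacobi forms, by testing in cohomology at level 2. In §5 Serre duality gives modularity of a generating series of Hecke correspondences, as in Borcherds's argument [Bo]. Theorem A is deduced in §6.

Chow groups have rational coefficients. We work over $\mathbb C$ until the end of §6. We write $\mathbf e(z)=e^{2\pi iz}$ and $q=\mathbf e(\tau)$.

## 2. Hecke correspondences and abelian surfaces

### 2.1. The motives

Let $G=\mathrm{GL}_2(\mathbb Q)^+$. It acts on cusp forms of all levels by
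$$f|x=(\det x)^{k+1}(x_{21}z+x_{22})^{-k-2}f(xz).$$

Let $\Gamma$ be a principal congruence subgroup of level at least 3. Let $E_\Gamma\to Y_\Gamma$ be the universal elliptic curve, with fibres $E_z=\mathbb C/(\mathbb Zz+\mathbb Z)$, and let $E^k_\Gamma$ be its fibre power. Scholl's projector $\varepsilon$ takes the part that is odd in each factor and alternating under permutations.

For $x\in G$, multiplication by $x_{21}z+x_{22}$ is a quasi-isogeny $E_{xz}\to E_z$. On homology, written as row vectors, it acts by $x$. The $k$-th power of its graph, over the curve
$$Z_x=(\Gamma'\cap x^{-1}\Gamma x)\backslash\mathfrak H\longrightarrow Y_\Gamma\times Y_{\Gamma'},$$
defines a morphism $[x]\colon M(E_\Gamma^k)^\varepsilon\to M(E_{\Gamma'}^k)^\varepsilon$ of Voevodsky motives. Denominators are cleared by the rule $[cx]=c^k[x]$. These morphisms compose like double cosets, and $[x]$ acts on cusp forms by $f\mapsto\sum_{x'\in\Gamma\backslash\Gamma x\Gamma'}f|x'$.

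**Lemma 1.** *Each $[x]$ descends uniquely to a morphism $M_\Gamma\to M_{\Gamma'}$ of Scholl motives. The restriction map*
$$\operatorname{Hom}(M_\Gamma,M_{\Gamma'})\to \mathrm{CH}^{k+1}(E_\Gamma^k\times E_{\Gamma'}^k)$$
*is injective.*

*Proof.* By [W1, §3] and duality there are exact triangles
$$T_-\to M(E^k_\Gamma)^\varepsilon\to M_\Gamma,\qquad M_\Gamma\to M^c(E^k_\Gamma)^\varepsilon\to T_+.$$
Here $T_-$ is a sum of copies of $\mathbb Q(k+1)[k+1]$, and $T_+$ is a sum of copies of $\mathbb Q[k+1]$. So $T_\pm$ has weight $\pm(k+1)$, and $k+1\ge2$. Orthogonality of weights gives
$$\operatorname{Hom}(M_\Gamma,M_{\Gamma'})\cong\operatorname{Hom}(M(E^k_\Gamma)^\varepsilon,M_{\Gamma'})\hookrightarrow\operatorname{Hom}(M(E^k_\Gamma)^\varepsilon,M^c(E^k_{\Gamma'})^\varepsilon).$$
The last group is the $\varepsilon\times\varepsilon$ part of the Chow group. ∎

For other congruence subgroups we define $M_\Gamma$ by taking invariants.

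### 2.2. The abelian surfaces

Fix $N\ge1$ and put
$$\Lambda=\mathbb Z\oplus N^{-1}\mathbb Z,\qquad W=\operatorname{End}\Lambda=\begin{pmatrix}\mathbb Z&N^{-1}\mathbb Z\\N\mathbb Z&\mathbb Z\end{pmatrix},\qquad\mu=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
For $u\in\mathbb Z$ let $\mathcal X_u=G\cap(u\mu+W)$. This set, and the function $x_{12}\bmod\mathbb Z$ on it, are invariant under $\Gamma_1(N)$ on both sides.

The matrix $\omega=\left(\begin{smallmatrix}0&-1/N\\1&0\end{smallmatrix}\right)$ normalizes $\Gamma_1(N)$. The set $\omega^{-1}\mathcal X_1$ consists of the integral matrices in $G$ congruent to $\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$ modulo $N$. Hence
$$\sum_{x\in\Gamma_1(N)\backslash\mathcal X_1,\ \det x=m/N}f|x=(f|\omega)\,T_m.\tag{1}$$

Let $B=Y_\Gamma\times Y_\Gamma$, with its two elliptic curves $E_1,E_2$. For $\Gamma$ small enough there is an abelian scheme $\pi\colon A\to B$, isogenous to $E_1\times E_2$, with
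$$H_1(A,\mathbb Z)=\{(\lambda_1,\lambda_1\mu+\lambda_2):\lambda_1,\lambda_2\in\Lambda\}.$$

Write classes in $H^2\cong H_2$ of a fibre as $(u,x,v)\in\mathbb Q\oplus M_2(\mathbb Q)\oplus\mathbb Q$. The outer coordinates refer to the two factors of $\Lambda\oplus\Lambda$, and the graph of $x$ has class $(1,x,\det x)$. The shear by $\mu$ fixes $(0,0,1)$ and sends the graph of $x$ to the graph of $x+\mu$. It follows that the integral classes on $A$ are the
$$D=(u,x,v)\quad\text{with}\quad u\in\mathbb Z,\quad x\in u\mu+W,\quad v\in-x_{12}+\mathbb Z,\tag{2}$$
and that $\chi(D)=D^2/2=uv-\det x$.

The components of the relative Néron–Severi scheme are of two kinds. Those with $x=0$ are copies of $B$. The others are the curves $Z_D=Z_x$, indexed by the $\Gamma\times\Gamma$-orbits of classes with $\det x>0$. These are smooth as schemes, because the Hodge condition $z_1=xz_2$ has nonzero differential. Their normal bundle is $R^2\pi_*\mathcal O$.

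For positive integers $a,b$ with $N\mid a$, the class $L=(a,0,b)$ is a polarization. Put $t=\chi(L)=ab$. After shrinking $\Gamma$, we represent $L$ by a symmetric line bundle rigidified along the zero section. The rational Chern classes of $T_{A/B}$ and $R^2\pi_*\mathcal O$ vanish, since the Hodge bundle on $Y_\Gamma$ is torsion.

### 2.3. The cycles

We use the Deninger–Murre decomposition [DM]. A class has *weight* $i$ in a factor $A$ if $[m]^*$ acts on it, in that factor, by $m^i$. Symmetric rigidified divisors have weight 2, and the Poincaré class has weight 1. The map $\pi_*$ kills all weights except 4. Push-forward along the diagonal $A\to A^r$ raises the total weight by $4(r-1)$.

Let $\mathsf p$ be the projector onto the part of weight 2 orthogonal to $L$, and put $D_0=\mathsf p(D)$. Call a class on the fibre power $A^k$ *negligible* if it is the image under $\mathsf p^{\otimes k}$ of a class supported on the union of the diagonals $\Delta_{ij}$. By weights, such a class is a sum of terms $(\mathsf p\otimes\mathsf p)(\Delta_{ij})\cdot\alpha$, with $\alpha$ pulled back from the other factors.

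For a series $C=\sum_{n,n'\ge1}c(n,n')X^nY^{n'}$ define
$$\mathcal R_k(C)=\sum_Dc\big(\chi(D),\chi(L-D)\big)\,D_0^{\times k}\ \in\ \mathrm{CH}^{k+1}(A^k).$$
The sum is over the finitely many curves $Z_D$ on which $D$ and $L-D$ are ample. Each term is pushed forward from $A^k\times_BZ_D$.

Push forward along an isogeny $A\to E_1\times E_2$ that is a scalar on rational homology, and apply $\varepsilon\times\varepsilon$. Then $D_0^{\times k}$ becomes the class of $[x]$, up to a nonzero constant independent of $D$. Negligible classes become zero, because a cycle on $\Delta_{ij}$ is fixed by the transposition $(ij)$ acting on $E_1^k$ alone. By Lemma 1,
$$\mathcal R_k(C)\text{ negligible}\ \Longrightarrow\ \sum_Dc\big(\chi(D),\chi(L-D)\big)[x]=0\ \text{ in }\operatorname{End}M_\Gamma.\tag{3}$$

## 3. Relations from a Quot scheme

**Proposition 2.** *Let $w,j,l\ge0$ be integers with $3j+4l\le w-12$ and $j\equiv w \pmod 2$. There is a series $C_{w,j,l}\in XY\,\mathbb Q[t][[X,Y]]$ with the following properties.*

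1. *$C_{w,j,l}(Y,X)=(-1)^wC_{w,j,l}(X,Y)$.*
2. *Its part of lowest degree is $XY(X-Y)^jH(X,Y)$, where $H$ is homogeneous of degree $l$, independent of $t$, and $H(1,1)\neq0$.*
3. *For every $(A,L)$ as in §2.2 with $k=2t-w\geq1$, the class $\mathcal R_k(C_{w,j,l})$ is negligible.*

The series does not depend on $N$, $a$ or $b$ except through $t$. This is essential in §4.

*Proof.* Put $s=2+j+l$.

**Step 1: the virtual class.** Let $\mathcal Q\to B$ be the relative Quot scheme of rank two subsheaves $F\subset U=\mathcal O\oplus\mathcal O$ with $\det F=L^{-1}$ in the relative Picard scheme and $c_2(F)=t-s$. It is projective over $B$. Give it the derived structure of the fibre of the determinant map, from the derived Quot scheme to the rigidified derived Picard scheme [STV].

At a point, $\operatorname{Ext}^2(F,U/F)$ is dual to $\operatorname{Hom}(U/F,F)=0$. The determinant induces on obstructions the map
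$$\operatorname{Ext}^1(F,U/F)\to\operatorname{Ext}^2(F,F)\xrightarrow{\mathrm{tr}}H^2(\mathcal O).$$
Its dual sends $1$ to the class of the extension $0\to F\to U\to U/F\to0$. This class is nonzero, since $U/F$ is a nonzero torsion sheaf. So the map is surjective, and $\mathcal Q$ has a perfect obstruction theory with
$$T^{\rm vir}=T_B+R\mathrm{Hom}(F,U)-R\mathrm{Hom}(F,F)-R^1\pi_*\mathcal O+R^2\pi_*\mathcal O.$$
By Riemann–Roch, its virtual dimension over $B$ is $2(t-s)-1$.

Let $\mathbb G_m$ act on the summands $U_1,U_2$ of $U$ with opposite weights. Write their equivariant Chern classes as $-\hbar/2$ and $\hbar/2$.

**Step 2: the integral.** Let $h$ be the restriction of $-c_1(F)$ to the zero section. On $\mathcal Q\times_BA^{k+4}$, with marked points $p_i$, form
$$h^j\prod_{i=1}^{k+4}\mathrm{ch}_2(F)(p_i)\cap[\mathcal Q]^{\rm vir},$$
and push it forward to $A^{k+4}$. Apply $\mathsf p$ in the first $k$ factors. In the last four factors, which we call auxiliary and label $1',\dots,4'$, project to weight 1. Then integrate these four factors against $L(p_{1'})L(p_{3'})\Delta_{1'2'}\Delta_{3'4'}$.

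The result is a class $\Omega\in\mathrm{CH}^*(A^k)[\hbar]$ of total degree $k+1+d$, where
$$d=j+2s+6-w=3j+2l+10-w<0.$$
Since $\Omega$ is a polynomial in $\hbar$, its coefficient of $\hbar^d$ vanishes. We compute this coefficient by virtual localization [GP].

**Step 3: the fixed loci.** A fixed subsheaf is $F_1\oplus F_2$, where $F_i\cong I_i\otimes\mathcal L_i^{-1}$ maps nontrivially to $\mathcal O$. Here $I_i$ is the ideal of a subscheme $\zeta_i$ of length $\nu_i$, and $\mathcal L_1\otimes\mathcal L_2=L$. Let $D$ and $D'=L-D$ be the classes of $\mathcal L_1$ and $\mathcal L_2$. Put $n=\chi(D)$ and $n'=\chi(D')$; both are nonnegative. Then
$$D\cdot D'=t-n-n',\qquad \nu:=\nu_1+\nu_2=n+n'-s.$$

Suppose first that neither $F_i$ equals $\mathcal O$. Consider the smooth scheme
$$S=A^{[\nu_1]}\times_BA^{[\nu_2]}\times_B\mathrm{Pic}^D.$$
On it, the complex $\mathcal V_i=R\mathrm{Hom}(I_i\otimes\mathcal L_i^{-1},\mathcal O)$ has amplitude $[0,1]$, because $I_i\otimes\mathcal L_i^{-1}$ has no sections. Write it as a complex of vector bundles $V_i^0\to V_i^1$. The fixed locus is the zero scheme of the induced section of $V_1^1(1)\oplus V_2^1(1)$ on $\mathbb P(V_1^0)\times_S\mathbb P(V_2^0)$.

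In $K$-theory, $R\mathrm{Hom}(F_i,F_i)=R\pi_*\mathcal O-T_{A^{[\nu_i]}/B}$. So the fixed part of $T^{\rm vir}$ is
$$T_B+R^1\pi_*\mathcal O-R^2\pi_*\mathcal O+\sum_i\big(T_{A^{[\nu_i]}/B}+\mathcal V_i(1)-\mathcal O\big).$$
The virtual class of a quasi-projective scheme depends only on the scheme and the $K$-class of its virtual tangent bundle [Si]. We therefore have three cases.

* If $D=(u,x,v)$ with $x\ne0$, the first three terms make up the tangent bundle of $\mathrm{Pic}^D$. The virtual class is the localized Euler class of the section above.
* If $x=0$, the virtual class has the extra factor $c_1(R^2\pi_*\mathcal O)=0$.
* In the excluded case, say $F_1=\mathcal O$, we have $\mathcal L_2=L$. The virtual class is the localized Euler class on $\mathbb P(V_2^0)$ over $A^{[\nu_2]}$, with no Picard factor. Step 4 will show that it contributes zero.

Consider the first case. Let $h_i$ be the hyperplane classes, and put
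$$a_1=h_1+\hbar/2,\qquad a_2=h_2-\hbar/2,\qquad\sigma=a_1-a_2.$$
By the projective bundle formula, the contribution is obtained by integrating over $S$ the class
$$\operatorname*{Res}_{h_1=0}\operatorname*{Res}_{h_2=0}\ (h_1+h_2)^j\,\Psi\,\prod_i\mathrm{ch}_2(F)(p_i),\tag{4}$$
where
$$\Psi=\frac{\mathrm{eu}\,R\mathrm{Hom}(F_1,F_2)\cdot\mathrm{eu}\,R\mathrm{Hom}(F_2,F_1)}{\prod_{i,i'}\mathrm{eu}\,R\mathrm{Hom}(F_i,U_{i'})}$$
and $\mathrm{eu}$ denotes the equivariant Euler class.

Write $\Psi=\Psi_0\Psi_1$, where $\Psi_0$ is the same expression with $I_1=I_2=\mathcal O$. The class $R\pi_*\mathcal L_i-\mathcal V_i$ is that of a vector bundle of rank $\nu_i$. Hence $\Psi_1$ contains no negative powers of $h_1$ or $h_2$.

**Step 4: the shape of a contribution.** After a finite étale cover of $Z_D$, represent $D$ by a symmetric rigidified line bundle. This identifies $\mathrm{Pic}^D$ with the dual abelian scheme. If $\xi$ is the Poincaré class, then $\ell_1=c_1(\mathcal L_1)=D+\xi$ and $\ell_2=c_1(\mathcal L_2)=D'-\xi$. Moreover
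$$\mathrm{ch}_2(F)=\tfrac12\sum_i(a_i+\ell_i)^2-[\zeta_1]-[\zeta_2].\tag{5}$$

We integrate over the Hilbert schemes by the recursion of [EGL, §§1–3]. For $r\ge1$, the nested Hilbert scheme is $\mathbb P(I)$ over $A^{[r-1]}\times_BA$, and it is generically finite of degree $r$ over $A^{[r]}$. On it, the two universal ideals differ in $K$-theory by $\mathcal O(1)\otimes\mathcal O_\Delta$. Powers of $c_1(\mathcal O(1))$ push forward to Segre classes of $I$. These are identities of sheaves and cycles, and they hold over a smooth base.

Each step of the recursion trades one point of $\zeta_1$ or $\zeta_2$ for a new marked point. After $\nu$ steps we integrate out the new points. Since $c(T_{A/B})=1$, the coefficients of the result are universal polynomials in the diagonals, the classes $\ell_1(p_i)$ and $\ell_2(p_i)$, and the classes $\pi_*(\ell_1^{r}\ell_2^{r'})$.

Now apply the projectors. A diagonal joining $r\ge2$ points has weight at least $4(r-1)$. It therefore survives only if it joins exactly two points, neither of them auxiliary. Such terms are negligible.

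Each auxiliary point must then carry the only monomial of weight 1, namely $\xi$. In particular, the loci with no Picard factor contribute zero. On the other loci, the four auxiliary points give
$$\big(\pi_*(L\xi^2)\big)^2=8t\,[0]$$
on the dual abelian scheme. Indeed, this class has codimension 2 and weight 4, so it is a multiple of the zero section, and its degree on a fibre is $4L^2$.

We may therefore put $\xi=0$ in all other factors. The classes $\pi_*(\ell_1^r\ell_2^{r'})$ then vanish unless $r+r'=2$, when they equal $2n$, $t-n-n'$ or $2n'$. Each of the first $k$ points carries a multiple of $D_0=-D'_0$. By Riemann–Roch,
$$\Psi_0=\frac{(-1)^t\sigma^{4(n+n')-2t}}{\big(h_1(h_1+\hbar)\big)^n\big(h_2(h_2-\hbar)\big)^{n'}}.$$
Summing over $\nu_1+\nu_2=\nu$, we find that $Z_D$ contributes, modulo negligible classes,
$$(-1)^{t+1}8t\;c(n,n')\,\hbar^d\,D_0^{\times k}.$$

The number $c(n,n')$ is given by a universal formula in $w,j,l,t,n,n'$. It vanishes if $n+n'<s$. It also vanishes if $nn'=0$, because one of the two residues then has no pole. Effective classes with $\chi>0$ are ample. So $\mathcal R_k(C)$ is negligible for $C=\sum c(n,n')X^nY^{n'}$.

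**Step 5: dependence on $t$.** Fix $w,j,l,n,n'$. Expand the product of (5) over the first $k$ points, and suppose we choose $-[\zeta_1]-[\zeta_2]$ at $r$ of them. If $r>\nu$, two of these points coincide on the support, so the term is negligible. If $r\le\nu$, there are $\binom{2t-w}{r}$ choices, and each of the other $k-r$ points contributes $\sigma D_0$.

Together with $\Psi_0$, these points give the power $\sigma^{4(n+n')-w-r}$, which is independent of $t$. The remaining integral has $r+4$ marked points. It depends on $t$ only through $D\cdot D'$, and does so polynomially. Hence $c(n,n')\in\mathbb Q[t]$.

**Step 6: the leading term.** If $n+n'=s$, there are no Hilbert schemes. The weight 1 part of (5) is then $\sigma\xi$. Putting $\hbar=1$, we get
$$c(n,n')=-\operatorname*{Res}_{h_1=0}\operatorname*{Res}_{h_2=0}\frac{(h_1+h_2)^j\sigma^{4s-w+4}}{\big(h_1(h_1+1)\big)^n\big(h_2(h_2-1)\big)^{n'}}.$$
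Substitute $X=h_1(h_1+1)$ and $Y=h_2(h_2-1)$. Then
$$X-Y=(h_1+h_2)\sigma,\qquad\sigma=\tfrac12\big(\sqrt{1+4X}+\sqrt{1+4Y}\big).$$
So the part of $C$ of degree $s$ is $XY(X-Y)^jH$, where $H$ is the part of degree $l$ of
$$\sigma^{m}\big/\sqrt{(1+4X)(1+4Y)},\qquad m=12+3j+4l-w\le0.$$
We have $H(1,1)=4^l\binom{m/2-1}{l}\neq0$.

Finally, exchanging $D$ and $D'$ shows that $\mathcal R_k(C(Y,X))=(-1)^w\mathcal R_k(C(X,Y))$. We take $C_{w,j,l}=\frac12\big(C(X,Y)+(-1)^wC(Y,X)\big)$, which has the same leading term. ∎

## 4. The relations are Jacobi forms

Put $Y=\mathbf e(z)$ and $X=\mathbf e(\tau-z)$, so that $q=XY$. Define
$$\vartheta=\prod_{i\ge0}\frac{(1-Xq^i)(1-Yq^i)}{(1-q^{i+1})^2},$$
$$P=\frac{\wp(\tau,z)}{(2\pi i)^2}=\frac1{12}+\sum_{i\ge0}\left(\frac{Xq^i}{(1-Xq^i)^2}+\frac{Yq^i}{(1-Yq^i)^2}-\frac{2q^{i+1}}{(1-q^{i+1})^2}\right).$$
With $\partial=X\partial_X-Y\partial_Y$, put
$$P_2=12P=1+\cdots,\qquad P_3=\partial P=X-Y+\cdots,\qquad P_4=\partial^2P=X+Y+\cdots.$$

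Let $R=\mathbb Q[P_2,P_3,P_4]$, graded by giving $P_i$ weight $i$. This is the coordinate ring of the affine Weierstrass cubic over the ring of modular forms of level one. It is free over that ring, with basis the $P_2^i$ and $P_2^iP_3$. It contains the discriminant $\Delta(\tau)$.

The function $Y^{-1}\vartheta^2$ is the weak Jacobi form of weight $-2$ and index 1. Its only zeros are double zeros at the lattice points. So if $C=\sum c(n,n')X^nY^{n'}$ lies in $\vartheta^{2t}R_{2t-k}$, then $\varphi=Y^{-t}C$ is a weak Jacobi form of weight $-k$ and index $t$. We need two standard facts.

**Torsion translates** [EZ, §1]. Suppose $a\mid t$ and $\alpha,\beta\in a^{-1}\mathbb Z$. The function
$$\varphi_{\alpha,\beta}=\mathbf e\big(t(\alpha^2\tau+2\alpha z+\alpha\beta)\big)\,\varphi(\tau,z+\alpha\tau+\beta)$$
depends only on $(\alpha,\beta)$ modulo $\mathbb Z^2$. It satisfies $\varphi_{\alpha,\beta}|\gamma=\varphi_{(\alpha,\beta)\gamma}$ for $\gamma\in \mathrm{SL}_2(\mathbb Z)$. Explicitly,
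$$\varphi_{\alpha,\beta}=\mathbf e(t\alpha\beta)\sum c(n,n')\,\mathbf e\big((n'-n)\beta\big)\,q^{(1-\alpha)n+\alpha n'-t\alpha(1-\alpha)}\,\mathbf e\big((n'-n+(2\alpha-1)t)z\big).\tag{6}$$

**Taylor coefficients** [EZ, §3]. For $0\le i\le k$ put
$$p_i(r,y)=\sum_{0\le m\le i/2}\frac{r^{i-2m}y^m}{m!\,(i-2m)!\,(k-i+1+m)!}.$$
The operator
$$\sum b(\nu,r)q^\nu\mathbf e(rz)\longmapsto\sum b(\nu,r)\,p_i(r,t\nu)\,q^\nu$$
intertwines the action of $\mathrm{SL}_2(\mathbb Z)$ in weight $-k$ and index $t$ with its action in weight $i-k$. After clearing denominators this identity is polynomial in the weight, so it applies to negative weights.

**Theorem 3.** *For every $(A,L)$ as in §2.2, every $k\ge1$ and every $C\in\vartheta^{2t}\Delta R_{2t-k-12}$, the class $\mathcal R_k(C)$ is negligible.*

*Proof.* The main point is that $C=C_{w,j,l}$ lies in $\vartheta^{2t}R_w$ for every $t$.

The series $P_3P_2^{-3/2}$ and $P_4P_2^{-2}$ are formal coordinates at $X=Y=0$. So there is a unique expansion
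$$C=\vartheta^{2t}\sum_{i,m\ge0}r_{i,m}(t)\,P_2^{(w-3i-4m)/2}P_3^iP_4^m,\qquad r_{i,m}\in\mathbb Q[t].$$
By symmetry, only $i\equiv w \pmod 2$ occurs. Suppose that $r_{i,m}\ne0$ for some pair with $3i+4m\ge w+2$, and take the lexicographically smallest such pair.

Choose $t=2b$ large, with $r_{i,m}(t)\ne0$. Put
$$k=2t-w,\qquad k_0=k-i,\qquad d=b-i-m.$$
Then $d>0$, the integer $k_0$ is even, and $k_0\ge4d+2$.

Write $C=C^++C^-$, where $C^+\in\vartheta^{2t}R_w$ collects the terms with a nonnegative power of $P_2$. By the choice of $(i,m)$, we have $C^-=(X-Y)^iJ$, where $J(X,X)$ has order exactly $m$.

For any series $C'$ with coefficients $c'(n,n')$, put
$$\mathcal DC'=\sum c'(n,n')\,p_i\big(n'-n,\ t(n+n'-b)/2\big)\,q^{(n+n'-b)/2}.$$
Let $\mathrm{CT}$ denote the constant term in $q$. We will show that the condition
$$\mathrm{CT}\big(f(\tau/2)\,\mathcal DC'\big)=0\quad\text{for all }f\in S_{k_0+2}(\Gamma_1(2))\tag{7}$$
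holds for $C$ and for $C^+$, but fails for $C^-$. This is a contradiction.

*Condition (7) holds for $C$.* Apply Proposition 2 with $N=2$ and $L=(2,0,b)$. The classes that occur are $D=(1,x,v)$ with $x\in\mathcal X_1$. For each $x$, every pair $n,n'\geq1$ with $n+n'=b-2\det x$ occurs once.

The primitive local system $\mathbb V$ has linear coordinates $(x,r)$ in which $D_0=(x,n'-n)$ and the quadratic form $-\chi$ equals $\det x+r^2/4t$. Consider the monodromy-equivariant polynomial map of degree $k$
$$(x,r)\longmapsto p_i(r,-t\det x)\,\mathrm{Sym}^{k_0}(x).$$
It is harmonic. To see this, note that the entries $g$ of $\mathrm{Sym}^{k_0}(x)$ are harmonic for $\det$. The Laplacian $\nabla^2_x$ of $\det$ therefore satisfies
$$\nabla_x^2\big((\det x)^eg\big)=4e(e+k_0+1)(\det x)^{e-1}g.$$
Under the full Laplacian $\nabla_x^2+4t\partial_r^2$, consecutive terms of $p_i$ then cancel.

The induced linear map on $H^2(B,\mathbb V^{\otimes k})$ thus kills negligible classes. It sends $D_0^{\times k}$ to $p_i(n'-n,-t\det x)$ times the cohomology class of $[x]$ in weight $k_0+2$. So the resulting combination of the $[x]$ is zero as a map from $H^1_c(Y_\Gamma,\mathrm{Sym}^{k_0})$ to $H^1(Y_\Gamma,\mathrm{Sym}^{k_0})$. By Eichler–Shimura it kills cusp forms. Using (1) and taking first Fourier coefficients gives (7).

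*Condition (7) holds for $C^+$.* By (6), $\mathcal DC^+$ is the image of $\varphi_{1/2,0}$ under the Taylor operator, where $\varphi=Y^{-t}C^+$. So it is a weakly holomorphic form of weight $-k_0$ on $\Gamma^0(2)$. It is holomorphic at the cusp other than $\infty$, since $\varphi_{0,1/2}$ has no negative powers of $q$. The residue theorem gives (7).

*Condition (7) fails for $C^-$.* The coefficient of $q^{(e-b)/2}$ in $\mathcal DC^-$ is obtained by applying a polynomial of degree exactly $i$ in $\partial$ to the part of $C^-$ of degree $e$, and setting $X=Y=1$. So it is a nonzero multiple of the coefficient of $X^{e-i}$ in $J(X,X)$. Hence $\mathcal DC^-$ begins with a nonzero multiple of $q^{-d/2}$.

Let $\eta$ be Dedekind's function, and let $\mathcal E=1+24q+\cdots$ span $M_2(\Gamma_1(2))$. The cusp form
$$f=\eta(\tau)^8\eta(2\tau)^8\left(\frac{\eta(2\tau)^{16}}{\eta(\tau)^8}\right)^{d-1}\mathcal E^{(k_0-2-4d)/2}=q^d+\cdots$$
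has weight $k_0+2$ and violates (7).

We have proved that $C_{w,j,l}\in\vartheta^{2t}R_w$ for all $t$. These series also vanish at $X=0$. At $X=0$, the basis elements $P_2^i$ and $P_2^iP_3$ become rational functions of $Y$ with distinct pole orders at $Y=1$. So an element of $R_w$ that vanishes at $X=0$ has cusp forms as its coefficients in this basis. It follows that $C_{w,j,l}\in\vartheta^{2t}\Delta R_{w-12}$.

For fixed $w$ and $t$, the $C_{w,j,l}$ are linearly independent: their leading terms differ either in degree or in order of vanishing along $X=Y$. Their number is $\dim R_{w-12}$. So they span $\vartheta^{2t}\Delta R_{w-12}$, and Proposition 2 finishes the proof. ∎

**Example.** Take $N=1$, $L=(2,0,6)$, $k=10$ and $C=\vartheta^{24}\Delta P_2$. Then $C(X,X)=X^2-24X^3+24X^4+\cdots$. In (3), the coefficient of $T_m$ is that of $X^{6-2m}$. So $T_2+24=0$ on the Chow motive of $\Delta$, in agreement with Ramanujan's $\tau(2)=-24$.

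## 5. Modularity

Fix $k\ge1$ and $N\ge1$. For $(u,j)\in\mathbb Z^2$ put
$$\Theta_{u,j}=\sum_{x\in\Gamma_1(N)\backslash\mathcal X_u/\Gamma_1(N)}\mathbf e(-jx_{12})\,[x]\,q^{\det x}\ \in\ \operatorname{End}(M_{\Gamma_1(N)})_{\mathbb C}[[q^{1/N}]].$$
This depends only on $(u,j)$ modulo $N$. On $\mathcal X_u$ we have $\det x\equiv-ux_{12} \pmod{\mathbb Z}$. Together with $[-x]=(-1)^k[x]$, this gives
$$\Theta_{u,j}(\tau+1)=\Theta_{u,j+u}(\tau),\qquad\Theta_{-u,-j}=(-1)^k\Theta_{u,j}.\tag{8}$$

**Theorem 4.** *For every linear form $\lambda$ on $\operatorname{End}(M_{\Gamma_1(N)})_{\mathbb C}$ there is an $f\in S_{k+2}(\Gamma_1(N))$ such that $f|\gamma=\lambda(\Theta_{u,j})$ for every $\gamma\in \mathrm{SL}_2(\mathbb Z)$ with bottom row $(u,j)$.*

*Proof.* Let $a\ge5$ be a multiple of $N$. Take $L=(a,0,b)$ with $a\mid b$, and take $C$ as in Theorem 3, allowing complex coefficients. Put $\varphi=Y^{-t}C$ and $\varphi[u,j]=\varphi_{u/a,j/a}(\tau,0)$. By (6),
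$$\varphi[u,j]=\sum c(n,n')\,\mathbf e\big(j(n'-n)/a\big)\,q^{((a-u)n+un'-u(a-u)b)/a}.$$

For $D=(u,x,v)$, the equations $n=\chi(D)$ and $n'=\chi(L-D)$ are equivalent to
$$(a-u)n+un'-u(a-u)b=-a\det x,\qquad n'-n=(a-u)b-av.$$
Both $D$ and $L-D$ are ample exactly when $0<u<a$ and $n,n'>0$. Summing $\mathbf e(-j(x_{12}+v))$ over $j$ modulo $a$ imposes the integrality condition (2) on $v$. So Theorem 3 and (3) say that
$$\sum_{u=1}^{a-1}\ \sum_{j\bmod a}\mathrm{CT}\big(\Theta_{u,j}\,\varphi[u,j]\big)=0.\tag{9}$$

We next show that enough families arise as $\varphi[u,j]$. By a *family* of weight $\kappa$ we mean a collection of weakly holomorphic forms $g_{u,j}$ of weight $\kappa$, indexed by the nonzero $(u,j)\in(\mathbb Z/a)^2$, with $g_{u,j}|\gamma=g_{(u,j)\gamma}$. Let $\mathcal A$ be the graded ring of families that are holomorphic at the cusps. It is a finite module over the ring of modular forms of level one.

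Evaluation at $z=(u\tau+j)/a$ gives a map $R_{\mathbb C}\to\mathcal A$. This map becomes surjective after inverting $\Delta$, because the nonzero $a$-torsion is a closed subscheme of the smooth affine Weierstrass cubic. So for some $e$, the image of $\Delta R_{\mathbb C}$ contains $\Delta^e\mathcal A$.

Let $\psi$ be the family obtained from the Jacobi form $(Y^{-1}\vartheta^2)^{a^2}$. It has no zeros on $\mathfrak H$, and $\psi_{u,j}$ has order $-u(a-u)$ in $q$ for $0\le u<a$.

Let $g$ be any family of weight $-k$ with $g_{0,j}=O(q^e)$ for all $j$. For large $i$ we have $g\psi^{-i}\in\Delta^e\mathcal A$. Hence $g_{u,j}=\varphi[u,j]$ for some $C$ as in Theorem 3, with $b=ia$. So (9) holds with $g$ in place of $\varphi$.

Families supported on the primitive pairs $(u,j)$ are the same as weakly holomorphic forms on $\Gamma_1(a)$. Let $\Sigma$ be the set of cusps of $X_1(a)$ with $u\ne0$. By (8), the series $\lambda(\Theta_{u,j})$ define formal expansions of weight $k+2$ at the points of $\Sigma$.

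Equation (9) says that these expansions have total residue zero against every weakly holomorphic form of weight $-k$ that vanishes to order $e$ at the cusps outside $\Sigma$. By Serre duality, they are the expansions of a weakly holomorphic form $f$ of weight $k+2$ on $\Gamma_1(a)$. That is, $f|\gamma=\lambda(\Theta_{u,j})$ whenever $a\nmid u$.

The case $(u,j)=(1,0)$ shows that $f$ does not depend on $a$. Varying $a$ gives the identity for all $u\ne0$. For $u=0$, replace $\gamma$ by $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)\gamma$, which changes neither side.

Finally, $\Theta_{u,j}$ depends only on $(u,j)$ modulo $N$ and has only positive powers of $q$. So $f$ is a cusp form on $\Gamma_1(N)$. ∎

**Corollary 5.** *For every such $\lambda$, the series $\sum_{m\geq1}\lambda(T_m)q^m$ lies in $S_{k+2}(\Gamma_1(N))$. The $T_m$ and the diamond operators generate a finite-dimensional commutative subalgebra of $\operatorname{End}M_{\Gamma_1(N)}$.*

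*Proof.* The first statement follows from (1) and the case $(u,j)=(1,0)$ of Theorem 4. It shows that the $T_m$ span a finite-dimensional space. By the usual multiplication rules, the algebra is spanned by the products $\langle d\rangle T_m$. ∎

## 6. Proof of Theorem A

It remains to pass from the $T_m$ to arbitrary double cosets. We do this by giving elements of Chow groups $q$-expansions.

Fix a principal congruence subgroup $\Gamma$ of level at least 3, and put
$$\Pi=\varinjlim_{\Gamma'}\operatorname{Hom}(M_{\Gamma},M_{\Gamma'}).$$
By §2.1, this is a right representation of $G$ over $\mathbb Q$, written $v\mapsto v|x$. Every vector is fixed by a congruence subgroup, and a scalar $c$ acts by $c^k$.

Put $n(\beta)=\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$ and $d(m)=\mathrm{diag}(1,m)$. A *Whittaker form* is a linear form $\mathcal W$ on $\Pi_{\mathbb C}$ such that $\mathcal W(v|n(\beta))=\mathbf e(\beta)\mathcal W(v)$ for all $\beta\in\mathbb Q$. It defines a formal $q$-expansion
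$$\mathbf q(v)=\sum_{m\in\mathbb Q_{>0}}m\,\mathcal W(v|d(m))\,q^m.$$
The map $\mathbf q$ commutes with the action of upper triangular matrices.

**Lemma 6.** *The map $\mathbf q$ is a $G$-equivariant map from $\Pi_{\mathbb C}$ to the space of cusp forms of weight $k+2$ and all levels.*

*Proof.* Let $v$ be fixed by $\Gamma_1(N)$, and let $\gamma=\left(\begin{smallmatrix}r&s\\u&j\end{smallmatrix}\right)\in \mathrm{SL}_2(\mathbb Z)$. We claim that
$$\mathcal W(v\,\Theta_{u,j})=N\,\mathbf q(v|\gamma).\tag{10}$$

The coefficient of $q^m$ on the left is the sum of $\mathbf e(-jx_{12})\mathcal W(v|x)$ over the $x\in\Gamma_1(N)\backslash\mathcal X_u$ of determinant $m$. Group these by the $\Gamma_1(N)$-orbit of the first column. Write that column as $g\,(r',u')^{\mathsf T}$, with $g\geq1$ and $r',u'$ coprime, and put $c=\gcd(u',N)$.

If there is a matrix $x$ with this first column, then all of them are the $x\,n(\beta/g)$ with $\beta\in c^{-1}\mathbb Z$. The stabilizer of the column in $\Gamma_1(N)$ translates $\beta$ by the multiples of $Nm/(cg)$. As a function of $\beta$, the summand is proportional to $\mathbf e(\beta/g-j\beta r')$. So the sum vanishes unless $g=1$ and $jr'\equiv1\pmod c$.

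The remaining columns form a single orbit, that of $(r,u)^{\mathsf T}$. For this column, matrices exist exactly when $m\in(c/N)\mathbb Z$, and there are then $Nm$ classes. Write $x=\gamma\,d(m)\,n(\beta)$. Then $\beta=jx_{12}-sx_{22}$, so each summand equals $\mathcal W(v|\gamma\, d(m))$. For the other $m$, the right side of (10) has coefficient zero too, since $v|\gamma$ is fixed by $n(N/c)$. This proves (10).

By Theorem 4, $\mathbf q(v)$ is a cusp form and $\mathbf q(v|\gamma)=\mathbf q(v)|\gamma$. Every element of $G$ is an element of $\mathrm{SL}_2(\mathbb Z)$ times an upper triangular matrix. So $\mathbf q(v|x)=\mathbf q(v)|x$ for all $x\in G$.

Finally, every vector is a translate of such a $v$: if $v'$ is fixed by $\Gamma(N)$, then $v'|\mathrm{diag}(N,1)$ is fixed by $\Gamma_1(N^2)$. ∎

**Lemma 7.** *If $\Pi'\subset\Pi$ is a nonzero subrepresentation, then some Whittaker form is nonzero on $\Pi'_{\mathbb C}$.*

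*Proof.* By Corollary 5, for some $N$ the space $\Pi'_{\mathbb C}$ contains a nonzero $\Gamma_1(N)$-invariant eigenvector $v$ of all the $T_m$. For squarefree $M$ put
$$\delta_M=\prod_{p\mid M}\Big(1-\frac1p\sum_{i\bmod p}n(i/p)\Big)\in\mathbb C[\mathbb Q/\mathbb Z].$$

We claim that $v|\delta_M\ne0$ for all $M$. Otherwise there are $M$ and a prime $p\nmid M$ such that $v'=v|\delta_M$ is nonzero and fixed by $n(1/p)$. The vector $v'$ is fixed by $\Gamma_1(NM^2)$, and it is still an eigenvector of $T_p$.

The action of $\mathrm{SL}_2(\mathbb Q)$ extends to a smooth action of $\mathrm{SL}_2(\mathbb A_f)$. We check that $\mathrm{SL}_2(\mathbb Q_p)$ fixes $v'$.

* If $p\nmid N$, then $v'$ is fixed by $\mathrm{SL}_2(\mathbb Z_p)$ and by the $p$-component of $n(1/p)$. These generate $\mathrm{SL}_2(\mathbb Q_p)$.
* If $p\mid N$, then $v'T_p=p\,v'|d(p)$. So $v'$ is an eigenvector of $d(p)$, and is therefore fixed by all $n(p^{-r})$. An open subgroup of $\mathrm{SL}_2(\mathbb Q_p)$ containing all upper unipotent matrices is the whole group.

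Thus $v'$ is fixed by all matrices of $\mathrm{SL}_2(\mathbb Z[1/p])$ congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo some $N'$ prime to $p$. Whenever $p^r\equiv1\pmod{N'}$, it follows that at level $N'$
$$v'\,T_{p^{2r}}=(1+p+\cdots+p^{2r})\,p^{rk}\,v'.$$
By Corollary 5, there is then a cusp form of weight $k+2$ with $|a_m|\ge m^{k/2+1}$ for infinitely many $m$. This contradicts Deligne's bound $a_m=O(m^{(k+1)/2+\epsilon})$, and proves the claim.

The ring $\mathbb C[\mathbb Q/\mathbb Z]$ is the ring of locally constant functions on the compact group of characters of $\mathbb Q/\mathbb Z$. The element $\delta_M$ is the indicator function of the characters that are nontrivial on $p^{-1}\mathbb Z/\mathbb Z$ for every $p\mid M$. By the claim and compactness, the support of $v$ contains an injective character $\chi$.

So there is a linear form on the $n(\mathbb Z)$-invariants of $\Pi_{\mathbb C}$ that transforms by $\chi$ and is nonzero on $v$. Extend it to $\Pi_{\mathbb C}$ by averaging over $n(\mathbb Z)$. Some automorphism of $\mathbb C$ carries $\chi$ to $\mathbf e$. Since $\Pi$ and $\Pi'$ are defined over $\mathbb Q$, conjugating by it gives the required Whittaker form. ∎

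**Proof of Theorem A.** Extension of scalars from $\mathbb Q$ to $\mathbb C$ is injective on rational Chow groups. We may pass to a principal level. Over $\mathbb C$, the modular curve is then a disjoint union of copies of $Y_\Gamma$, and an element of $\mathcal H_K$ is a matrix of rational combinations of the $[x]$. So it suffices to treat one such combination $T$ that kills $S_{k+2}(\Gamma)$.

As an element of $\Pi$, the endomorphism $T$ is $\mathrm{id}\cdot T$. For every Whittaker form, Lemma 6 gives
$$\mathbf q(\mathrm{id}\cdot T)=\mathbf q(\mathrm{id})\,T=0,$$
because $\mathbf q(\mathrm{id})\in S_{k+2}(\Gamma)$. So every Whittaker form vanishes on the subrepresentation generated by $T$. By Lemma 7, $T=0$. ∎

**Proof of Corollary B.** By Theorem A, the image of $\mathcal H_K$ in $\operatorname{End}M_K$ is the same algebra as its image on cusp forms.

For (1), let $f$ have level $N$, and let $\mathbb T$ be the classical Hecke algebra of $S_{k+2}(\Gamma_1(N))$. By newform theory, $\mathbb T\otimes\mathbb Q(f)$ contains an idempotent $e_f$ that cuts out $f$ and satisfies $T_me_f=a_me_f$. Take $M(f)$ to be its image on Scholl's motive.

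For (2), the image of $\mathcal H_K\otimes\overline{\mathbb Q}$ on cusp forms is $\prod_\pi\operatorname{End}(\pi^K)$. Matrix units in this algebra give the decomposition. The realizations have rank two by multiplicity one and Eichler–Shimura. For $K'\subset K$, the motive $M_K$ is the image on $M_{K'}$ of the idempotent of $K$, so $M(\pi)$ does not depend on $K$. ∎
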